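\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{CORO*}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\glie}{\mathfrak g}
\newcommand{\alie}{\mathfrak a}
\newcommand{\clie}{\mathfrak c}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ical}{\mathcal I}
\newcommand{\wn}{\widetilde\nabla}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
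\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\title[Superrigidity of Anosov cocycles]{On superrigidity of volume-preserving Anosov cocycles of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a linear higher-rank simple Lie group, acting ergodically on a probability space $X$, and let $M$ be a closed manifold. Let $\alpha\colon\Gamma\times X\to\Diff^{2+\textrm{H\"older}}_{\Vol}(M)$ be a bounded measurable cocycle which is Anosov over one element of $\Gamma$. We prove that $M$ is diffeomorphic to an infranilmanifold and that $\alpha$ is cohomologous, through a measurable family of $C^{2+\textrm{H\"older}}$ diffeomorphisms, to a cocycle of affine maps. This extends cocycle superrigidity from linear groups to diffeomorphism groups in the Anosov case, with no assumption on $X$ or on the topology of $M$.
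\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a countable group $\Gamma$ act on a standard probability space $(X,\nu)$, ergodically and preserving $\nu$. Let $M$ be a closed connected smooth manifold. A measurable map $\alpha\colon\Gamma\times X\to\Diff^2(M)$ is a \textbf{cocycle} if $\alpha(\gamma\gamma',x)=\alpha(\gamma,\gamma'x)\circ\alpha(\gamma',x)$. It is \textbf{bounded in $C^{2+\eta}$} if, for each $\gamma$, the $C^{2+\eta}$ norm of $\alpha(\gamma,x)$ is essentially bounded in $x$. We call $\alpha$ an \textbf{Anosov cocycle} if there are $\gamma_0\in\Gamma$, constants $K,\lambda>0$, and for almost every $x$ a splitting $TM=E^s_x\oplus E^u_x$, such that $D\alpha(\gamma_0,x)$ carries the splitting at $x$ to the one at $\gamma_0x$ and
\[
\|D\alpha(\gamma_0^n,x)|_{E^s_x}\|\le Ke^{-\lambda n},\qquad \|D\alpha(\gamma_0^{-n},x)|_{E^u_x}\|\le Ke^{-\lambda n}\qquad(n\ge0).
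\]

When $X$ is a point, these are the Anosov actions. For a different kind of example, let $\mathcal O$ be an order in a central division algebra of degree $n\ge3$ over $\mathbb Q$ that splits over $\R$. Its units of norm one form a cocompact lattice $\Lambda<\SL(n,\R)$. Over $g\Lambda\in X=\SL(n,\R)/\Lambda$ place the torus $\mathrm{Mat}_n(\R)/g\mathcal O$. Any lattice $\Gamma<\SL(n,\R)$ acts on this bundle by left multiplication, and a bounded trivialization gives an Anosov cocycle of automorphisms of $\mathbb T^{n^2}$. This cocycle is not cohomologous to a homomorphism. Otherwise its reduction modulo a large prime would be a coboundary on a finite-index subgroup, whereas such a subgroup is ergodic on every congruence cover of $X$ by Moore's theorem.

Zimmer's cocycle superrigidity theorem classifies the cocycles of a higher-rank lattice with values in a linear group, over an arbitrary ergodic base \cite{Zim80,Zim84,FM03}. Whether it has an analogue with values in the group of volume-preserving diffeomorphisms is a guiding problem of the Zimmer program; see \cite{Zim87,Fis11}. We solve this problem for bounded Anosov cocycles. For $\SL(n,\Z)$ the answer reads as follows.

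\begin{CORO*}[$\SL(n,\Z)$-case of Theorem~\ref{thm:main}]
Let $n\ge3$, and let $\alpha\colon\SL(n,\Z)\times X\to\Diff_{\Vol}^{3}(M)$ be an Anosov cocycle, bounded in $C^3$, over an ergodic probability-preserving action. Then $M$ is diffeomorphic to an infranilmanifold, and a measurable family of $C^2$ diffeomorphisms makes $\alpha$ affine.
\end{CORO*}

Recall the terminology. For a simply connected nilpotent Lie group $N$, put $\Aff(N)=N\rtimes\Aut(N)$. An \textbf{infranilmanifold} is a manifold $Y=\Pi\backslash N$, where $\Pi<\Aff(N)$ acts freely and contains a lattice of $N$ with finite index. The normalizer of $\Pi$ in $\Aff(N)$ induces the group $\Aff(Y)$ of affine maps of $Y$.

Throughout, $G=\mathbf G(\R)$, where $\mathbf G$ is a connected, simply connected, almost $\R$-simple algebraic group of $\R$-rank at least two. Every connected linear simple Lie group of higher rank is a quotient of such a group by a finite central subgroup, so its lattices are covered as well.

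\begin{theorem}\label{thm:main}
Let $\Gamma<G$ be a lattice with an ergodic probability-preserving action on $(X,\nu)$, let $M$ be a closed connected smooth manifold, and let $\eta>0$. Suppose that $\alpha\colon\Gamma\times X\to\Diff^{2+\eta}(M)$ is an Anosov cocycle, bounded in $C^{2+\eta}$, whose values preserve a smooth positive density. Then there are an infranilmanifold $Y$, a number $\theta>0$, and a measurable family of $C^{2+\theta}$ diffeomorphisms $\varphi(x)\colon M\to Y$ such that
\[
\varphi(\gamma x)\circ\alpha(\gamma,x)\circ\varphi(x)^{-1}\in\Aff(Y)
\]
for every $\gamma\in\Gamma$ and almost every $x$.
\end{theorem}

As the base is arbitrary, the theorem applies to smooth actions that are hyperbolic only along the fibers of a fibration. In the next statement the action on $B$ need not be algebraic, nor be dominated by the dynamics on the fibers.

\begin{corollary}\label{cor:fibered}
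Let $\Gamma$ act smoothly on a closed manifold, preserving a volume and a smooth fibration with connected fibers over a base $B$. Suppose that the action on $B$ is ergodic and that some element is uniformly hyperbolic on the vertical tangent bundle. Then the fibers are diffeomorphic to an infranilmanifold. Moreover, almost every fiber has an infranilmanifold structure, depending measurably on the fiber, such that $\Gamma$ maps fibers to fibers affinely.
\end{corollary}

The theorem says nothing about cocycles without uniform hyperbolicity, and it gives only finite regularity of $\varphi(x)$. In particular we leave the following open.

\begin{question}
Is $\varphi(x)$ of class $C^\infty$ when $\alpha$ is bounded in every $C^r$? Can boundedness be weakened to an integrability condition, as in the linear theory?
\end{question}

\subsection{Motivation and history}
Two lines of work lead to Theorem~\ref{thm:main}.
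\begin{enumerate}
\item Cocycles with values in diffeomorphism groups.
\item Anosov actions of lattices.
\end{enumerate}

In the first, the known results mostly concern fibers that carry little dynamics. Witte and Zimmer \cite{WZ01} and Navas \cite{Nav06} studied cocycles into groups of transformations of the circle over measure-preserving actions. Ni\c tic\u a and T\"or\"ok \cite{NT95} and Damjanovi\'c and Xu \cite{DX20} studied regular diffeomorphism-valued cocycles over Anosov actions, under smallness or bunching conditions. There the hyperbolicity is in the base. Here it is in the fiber, and the base has no topology.

The second line is the case where $X$ is a point. Rigidity of Anosov lattice actions was studied by Hurder \cite{Hur92}, Katok, Lewis and Zimmer \cite{KLZ96}, and Goetze and Spatzier \cite{GS99}. On a given nilmanifold, global rigidity theorems are due to Margulis and Qian \cite{MQ01} and to Brown, Rodriguez Hertz and Wang \cite{BRHW17}. The closest earlier result is the recent theorem of Lee and Maldonado \cite{LM26}. It is the case of Theorem~\ref{thm:main} in which $X$ is a point, and in that case they also obtain a $C^\infty$ conjugacy for $C^\infty$ actions. For general $X$ we know of no earlier classification, even when $M$ is a torus.

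We use several techniques from \cite{LM26}: the algebra generated by conjugates of a stable projection, the regularization of a measurable invariant connection, the estimate of parallel transport along a primitive weight, and the algebraic argument that removes curvature. Their algebraic statements are reproved below where they are needed.

Two difficulties are specific to cocycles. The first is the step from a measurable invariant metric to a H\"older one. For a single Anosov diffeomorphism this is a theorem of Butler \cite{But18}, whose proof relies on periodic orbits. A sequence of maps driven by a measurable system need not have any, and we prove a version that does without them (Theorem~\ref{thm:holder}). The second is that the invariant structures are bounded on each fiber, but not uniformly in $x$. Their estimates are thus available only at return times to good subsets of $X$.

\subsection{Outline of proof and standing assumptions}

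\begin{setting}[Standing assumptions]
We fix $G,\Gamma,X,M,\alpha,\gamma_0$ as in Theorem~\ref{thm:main}, and a smooth Riemannian metric on $M$ with Levi-Civita connection $\nabla^0$. Let $V=\R^{\dim M}$, let $\Vol$ be the invariant smooth probability measure on $M$, and put $\mu=\nu\times\Vol$. The group $\Gamma$ acts on $(X\times M,\mu)$ by
\[
\gamma z=(\gamma x,\alpha(\gamma,x)y),\qquad z=(x,y).
\]
The sets $\{x\}\times M$ are the \textbf{fibers}. We write $D_z\gamma=D_y\alpha(\gamma,x)$, and we denote the action of $\gamma_0$ on $X\times M$ by $F$. We freely discard $\Gamma$-invariant null subsets of $X$.
\end{setting}

\textbf{\S\ref{sec3}. H\"older regularity along the fibers.} A measurable metric preserved by a H\"older linear cocycle over $F$ is H\"older on almost every fiber. We shadow an arbitrary orbit segment by one with bounded distortion. This rules out exponential growth at every point of the fiber.

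\textbf{\S\ref{sec4}. A compact reduction $P$.} Superrigidity gives a representation $\rho$ and a measurable frame. Conjugates of the stable projection generate the span of $\rho(G)$, so the factor $\rho(\gamma)$ of the derivative is H\"older. The remaining factor is covered by \S\ref{sec3}.

\textbf{\S\ref{sec5}. An invariant connection $\nabla$.} Superrigidity also gives a measurable invariant connection. Its H\"older components form an ideal in a semisimple algebra, and we show that this ideal is everything.

\textbf{\S\ref{sec6}. A connection $\wn$ with parallel torsion.} Recurrence gives a Lipschitz bound for $P$ along a sequence of scales, which is enough. We correct $\nabla$ to a connection $\wn$ that preserves $P$. A second use of recurrence shows that its torsion is parallel.

\textbf{\S\ref{sec7}--\S\ref{sec8}. The infranilmanifold.} On almost every fiber $\wn$ is flat, and its torsion defines a nilpotent Lie algebra. The developing maps give $\varphi(x)$.

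\section{Preliminaries}\label{sec2}

\subsection{Lie groups, lattices, and weights}
The group $G$ is connected and its Lie algebra $\glie$ is simple. Its finite-dimensional continuous representations are algebraic and completely reducible. A nontrivial representation is injective and traceless on $\glie$. By Borel density, every $\Gamma$-invariant subspace of a representation is $G$-invariant.

\begin{theorem}[Prasad--Raghunathan \cite{PR72}]
There are a Cartan decomposition $\glie=\mathfrak k\oplus\mathfrak p$, a maximal abelian subspace $\alie\subset\mathfrak p$, and a subgroup $\Delta<\Gamma$ with the following properties. Each $\delta\in\Delta$ is a product $\exp(H_\delta)m_\delta$, where $H_\delta\in\alie$ and $m_\delta\in\exp\mathfrak k$ centralizes $\alie$. The vectors $H_\delta$ form a lattice in $\alie$.
\end{theorem}

We fix these data. Every nonempty open cone in $\alie$ contains some $H_\delta$. A \textbf{weight} always means a weight of $\alie$, and $V_\xi$ denotes a weight space.

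\begin{lemma}[\cite{LM26}]\label{lem:primitive}
An irreducible real representation of $G$ without zero weight has a weight $\xi$ with the following property. If $\zeta,\zeta'$ are weights of any representations and $\zeta-\zeta'=t\xi$, then $t\in\Z$.
\end{lemma}

\begin{proof}
Take a weight $\xi$ of least norm. By the theory of $\mathfrak{sl}_2$, all weights are integral on each coroot $\beta^\vee$. If $\xi(\beta^\vee)\ge2$, then $\xi-\beta$ is a weight and
\[
|\xi-\beta|^2=|\xi|^2+|\beta|^2(1-\xi(\beta^\vee))<|\xi|^2,
\]
which is impossible. Since $\xi\neq0$ and the coroots span $\alie$, some root has $\xi(\beta^\vee)=1$. Evaluate $\zeta-\zeta'$ on this coroot.
\end{proof}

We call such a weight \textbf{primitive}.

\subsection{Cocycle superrigidity}

\begin{theorem}[Zimmer; Fisher--Margulis {\cite[Theorem~1.4]{FM03}}]\label{thm:FM}
Let $\Gamma$ act ergodically on a probability space $S$, preserving the measure. Let $H$ be the group of real points of a linear algebraic group, and let $B\colon\Gamma\times S\to H$ be a cocycle with $\log^+\|B(\gamma,\cdot)\|\in L^1$ for each $\gamma$. Then $B$ is measurably cohomologous to $\rho(\gamma)\kappa(\gamma,s)$, where $\rho\colon G\to H$ is a continuous homomorphism and $\kappa$ is a cocycle into a compact subgroup centralizing $\rho(G)$.
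\end{theorem}

\subsection{Fields on $X\times M$}
A \textbf{field} assigns measurably to $z=(x,y)$ an element of $\Ecal_y$, where $\Ecal$ is a smooth vector bundle over $M$. It is \textbf{fiberwise H\"older} if there is $\theta>0$ such that, on almost every fiber, it agrees almost everywhere with a $\theta$-H\"older section. We then always use that section, so that almost-everywhere identities hold at every point of almost every fiber. The field is \textbf{bounded H\"older} if moreover the H\"older norms are bounded in $x$. The same terms apply to bundle maps over $F$. Nearby fibers of $\Ecal$ are identified by parallel transport along short geodesics, for a fixed metric connection.

We use the following consequence of Birkhoff's theorem and Poincar\'e recurrence. If $\mathsf T$ is an invertible probability-preserving map, $u$ is measurable, and $u\circ\mathsf T-u$ is bounded, then
\begin{equation}\label{eq:tempered}
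u\circ\mathsf T^n=o(|n|)\quad\text{almost everywhere, as }n\to\pm\infty.
\end{equation}

\subsection{Anosov sequences}
For almost every $x$, the maps $\alpha(\gamma_0,\gamma_0^nx)$, $n\in\Z$, form a $C^2$-bounded uniformly hyperbolic sequence. Stable manifold theory applies to such sequences; see \cite[\S6.2]{KH95} and \cite[Chapter~III]{LQ95}. After adjusting $K$ and $\lambda$, it gives the following, with constants independent of $x$.
\begin{itemize}
\item[(A1)] The projection onto $E^s$ along $E^u$ is a bounded H\"older field.
\item[(A2)] Each point $z$ has local stable and unstable discs $W^s(z)$, $W^u(z)$ of uniform size in its fiber. Distances in them are contracted by a factor $Ke^{-\lambda n}$ under $F^n$ and $F^{-n}$, respectively. For nearby points $z,z'$ of one fiber, $W^u(z)\cap W^s(z')$ is a single point $[z,z']$, within $Kd(z,z')$ of both.
\item[(A3)] Both foliations are absolutely continuous. That is, the conditional measures of $\Vol$ on the discs are equivalent to leaf volume, and the holonomies preserve null sets.
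\end{itemize}

\subsection{A Lipschitz criterion}
The next lemma is an elementary variant of \cite[Lemma~3.4]{GHS08}.

\begin{lemma}\label{lem:lip}
Let $Z_1,\dots,Z_d$ be a continuous frame on an open subset of $\R^d$. Let $u$ be a continuous function which is Lipschitz, with a common constant, along all integral curves of the $Z_j$. Then $u$ is locally Lipschitz.
\end{lemma}

\begin{proof}
Work in a small ball, where the frame is nearly constant. Given $y,y'$, write $y'-y=\sum t_jZ_j(y)$. Starting at $y$, follow an integral curve of each $Z_j$ in turn for time $t_j$; such curves exist by Peano's theorem. The endpoint $y_1$ satisfies $|y_1-y'|\le\frac12|y-y'|$ and $|u(y_1)-u(y)|\le K|y-y'|$. Repeat from $y_1$, sum the geometric series, and use the continuity of $u$ at $y'$.
\end{proof}

\section{H\"older regularity along the fibers}\label{sec3}

In this section we prove the following.

\begin{theorem}\label{thm:holder}
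Let $\Ecal\to M$ be a smooth vector bundle. Let $L$ be a linear cocycle on $\Ecal$ over $F$, with $L$ and $L^{-1}$ bounded H\"older. Suppose that $L$ preserves a measurable field $h$ of inner products.
\begin{enumerate}
\item The fields $h$ and $h^{-1}$ are fiberwise H\"older.
\item If a measurable field $s$ satisfies $s(Fz)=L_zs(z)+a(z)$ with $a$ bounded H\"older, then $s$ is fiberwise H\"older.
\end{enumerate}
\end{theorem}

When $X$ is a point this follows from \cite{But18}. The holonomies in \S\ref{sec3.1} are standard; see \cite{KS10}. The use of shadowing to compare growth rates goes back to \cite{Kal11,But18}.

Assertion (2) follows from (1), as in \cite{LM26}. Indeed, the cocycle $(w,t)\mapsto(Lw+ta,t)$ on $\Ecal\oplus\R$ preserves the quadratic form $h(w-ts,w-ts)+t^2$, and the coefficients of this form determine $s$ smoothly.

To prove (1), we may pass to ergodic components and assume that $\gamma_0$ is ergodic on $X$. For an invertible map $B$ put $\|B\|_\pm=\max\{\|B\|,\|B^{-1}\|\}$. Let $\theta$ be a H\"older exponent of $L^{\pm1}$, and choose $\Lambda_0$ with $\|L\|_\pm\le e^{\Lambda_0}$. Invariance of $h$ gives
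\begin{equation}\label{eq:Lh}
\|L^n_z\|_\pm^2\le\|h(z)\|_\pm\,\|h(F^nz)\|_\pm .
\end{equation}

\subsection{Holonomies at tame points}\label{sec3.1}
Call $z$ \textbf{$k$-tame} if $\|L^n_z\|_\pm\le ke^{\lambda\theta|n|/3}$ for all $n\in\Z$. Apply \eqref{eq:tempered} to $\log\|h\|_\pm$. Together with \eqref{eq:Lh}, it shows that almost every point is $k$-tame for some $k$.

\begin{claim}\label{cl:hol}
There are an $F$-invariant conull set $Z\subset X\times M$ and constants $K_k$ with the following property. If $z,z'\in Z$, the point $z$ is $k$-tame, and $z'\in W^s(z)\cup W^u(z)$, then
\[
\|h(z')\|_\pm\le K_k\|h(z)\|_\pm,\qquad \|h(z')-h(z)\|\le K_k\|h(z)\|\,d(z,z')^\theta .
\]
\end{claim}

\begin{proof}
We treat $z'\in W^s(z)$; the other case is symmetric. Write $L_{F^nz'}=L_{F^nz}(I+E_n)$. Both $E_n$ and $(I+E_n)^{-1}-I$ are $O(e^{-\lambda\theta n}d(z,z')^\theta)$. The maps $H_n=(L^n_z)^{-1}L^n_{z'}$ satisfy
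\[
H_{n+1}=\bigl(I+(L^n_z)^{-1}E_nL^n_z\bigr)H_n .
\]
Hence $H_n$ converges to a map $H$ with $\|H^{\pm1}-I\|=O_k(d(z,z')^\theta)$. It suffices to show that $h(z')=H^*h(z)$.

By Lusin's theorem there are increasing sets $Z_j$, with $\mu(Z_j)\to1$, on each of which $h^{\pm1}$ is bounded and uniformly continuous along the fibers. Let $Z$ consist of the points along whose orbits $h$ is invariant and whose forward and backward frequencies of visits to some $Z_j$ exceed $1/2$. This set is conull by Birkhoff's theorem.

For $z,z'\in Z$ there are infinitely many $n>0$ for which $F^nz$ and $F^nz'$ lie in the same $Z_j$. Along these times the ratio of the forms $h(F^nz')$ and $h(F^nz)$ tends to $1$. Their pullbacks by $L^n_{z'}$ are $h(z')$ and $H_n^*h(z)$. Thus $h(z')=H^*h(z)$.
\end{proof}

\subsection{Shadowing with bounded distortion}
Fix $r>0$ much smaller than the size of the local discs. Let $Z'$ be the set of $k$-tame points $z\in Z$ with $\|h(z)\|_\pm\le k$. For large $k$ there is a set $X_0\subset X$ of positive measure over which $Z'$ meets every $r$-ball of the fiber in positive volume. Fix such a $k$. We may assume that $Z$ is conull in each fiber.

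\begin{claim}\label{cl:shadow}
There is a constant $K'$ with the following property. If $x\in X_0$ and $\gamma_0^Nx\in X_0$ with $N>0$, then for every $z_0$ in the fiber over $x$ there is $z$ in that fiber with
\[
\|L^N_z\|_\pm\le K',\qquad d(F^jz,F^jz_0)\le K'\bigl(e^{-\lambda j}+e^{-\lambda(N-j)}\bigr)\quad(0\le j\le N).
\]
\end{claim}

\begin{proof}
By (A3), choose $z_1\in Z'$ within $r$ of $z_0$ such that almost every point of $W^u(z_1)$ lies in $Z$. Put $w=[z_1,z_0]$. Consider the stable discs through the points of $Z'$ within $r$ of $F^Nw$. By (A3) they meet $W^u(F^Nw)$ in a set of positive leaf volume. The image of this set under $F^{-N}$ has positive leaf volume in $W^u(z_1)$, so it contains a point $z\in Z$.

Now $z$ lies on the unstable disc of a point of $Z'$, and $F^Nz$ lies on the stable disc of a point of $Z'$. Claim~\ref{cl:hol} bounds $\|h\|_\pm$ at both points, and \eqref{eq:Lh} gives the first inequality. For the second, compare the orbits of $z$ and $z_0$ with that of $w$, using (A2).
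\end{proof}

\subsection{Subexponential growth on the whole fiber}
Put
\[
g_n(x)=\max_{y\in M}\log\|L^n_{(x,y)}\|_\pm .
\]
This sequence is subadditive over $\gamma_0$. By Kingman's theorem, $g_n/n$ converges almost everywhere to a constant $\chi\ge0$.

\begin{claim}
$\chi=0$.
\end{claim}

\begin{proof}
Suppose $\chi>0$. Choose $t\in(0,1/2)$ and then $\varepsilon>0$ so that
\begin{equation}\label{eq:choice}
\chi(1-2t)-3\varepsilon>2\Lambda_0t,\qquad 5\varepsilon<\lambda\theta t .
\end{equation}
For almost every $x$ and all large $N$,
\begin{equation}\label{eq:sub}
g_N(x)\ge(\chi-\varepsilon)N,\qquad g_{j-i}(\gamma_0^ix)\le\chi(j-i)+\varepsilon N\quad(0\le i\le j\le N).
\end{equation}
To see the second inequality, fix $q$ with $\int g_q\,d\nu\le(\chi+\varepsilon/2)q$. Subadditivity bounds $g_{j-i}(\gamma_0^ix)$ by $q^{-1}\sum_{i\le l<j}g_q(\gamma_0^lx)+2q\Lambda_0$. By Birkhoff's theorem the sum is $(j-i)\int g_q\,d\nu+o(N)$, uniformly in $i$ and $j$.

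Take such an $x\in X_0$ and a large $N$ with $\gamma_0^Nx\in X_0$. Put $m=\lfloor tN\rfloor$ and $n=N-2m$. By subadditivity and \eqref{eq:sub}, $g_n(\gamma_0^mx)\ge\chi n-3\varepsilon N$. So there is $z_0$ over $x$ with
\[
\|L^n_{F^mz_0}\|_\pm\ge e^{\chi n-3\varepsilon N}.
\]
Let $z$ be given by Claim~\ref{cl:shadow}. Between times $m$ and $N-m$ the two orbits are $O(e^{-\lambda m})$ apart. Replace the factors of the product one at a time, and bound the partial products by \eqref{eq:sub}. This gives
\[
\bigl\|(L^n_{F^mz})^{\pm1}-(L^n_{F^mz_0})^{\pm1}\bigr\|=O\bigl(Ne^{\chi n+2\varepsilon N-\lambda\theta m}\bigr)=o\bigl(e^{\chi n-3\varepsilon N}\bigr).
\]
Therefore
\[
\tfrac12e^{\chi n-3\varepsilon N}\le\|L^n_{F^mz}\|_\pm\le e^{2\Lambda_0m}\|L^N_z\|_\pm\le K'e^{2\Lambda_0tN}.
\]
For large $N$ this contradicts \eqref{eq:choice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
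Kingman's theorem for $\gamma_0^{-1}$ gives the same limit $\chi=0$ in negative time. Hence, for almost every $x$, there is $k(x)$ such that every point over $x$ is $k(x)$-tame. By (A3), almost every pair $z,z'$ of nearby points over $x$ has $z,z',[z,z']\in Z$. Apply Claim~\ref{cl:hol} twice. Its first inequality shows that $h^{\pm1}$ is essentially bounded on the fiber. Its second then gives $\|h(z)-h(z')\|\le K(x)d(z,z')^\theta$ for almost every such pair. Mollification yields a $\theta$-H\"older representative, which is positive definite.
\end{proof}

\begin{corollary}\label{cor:erg}
The action of $\Gamma$ on $(X\times M,\mu)$ is ergodic.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:holder}(2) with $L=1$ and $a=0$, the indicator function of an invariant set is fiberwise H\"older. Since $M$ is connected, it is a function of $x$ alone, and so it is constant.
\end{proof}

\section{H\"older compact group reduction $P$}\label{sec4}

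A frame at $y\in M$ is a linear isomorphism $V\to T_yM$. The goal of this section is the following.

\begin{theorem}\label{thm:reduction}
There are a representation $\rho\colon G\to\GL(V)$ without zero weight, a compact group $C<\GL(V)$ centralizing $\rho(G)$, and a measurable family of H\"older principal $C$-subbundles $P_x$ of the frame bundle of $M$, such that
\begin{equation}\label{eq:equiv}
D_z\gamma\;P_z=P_{\gamma z}\,\rho(\gamma)
\end{equation}
for all $\gamma\in\Gamma$ and all $z$ in almost every fiber.
\end{theorem}

\subsection{The measurable frame}
Corollary~\ref{cor:erg} lets us apply Theorem~\ref{thm:FM} to the derivative cocycle, in a bounded measurable trivialization of $TM$. We obtain a measurable frame $b$ with
\begin{equation}\label{eq:frame}
D_z\gamma\;b_z=b_{\gamma z}\,\rho(\gamma)\kappa(\gamma,z).
\end{equation}
Choose an inner product on $V$ for which $d\rho(\mathfrak k)$ is skew and $d\rho(\mathfrak p)$ is symmetric. Averaging over the compact group containing the values of $\kappa$ keeps these properties. So we may assume that $\kappa$ takes values in
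\[
C=\{c\in\mathrm O(V): c\text{ centralizes }\rho(G)\}.
\]
The weight spaces are orthogonal. They are preserved by $C$ and by the orthogonal maps $\rho(m_\delta)$.

Almost every $F$-orbit returns infinitely often, in both time directions, to a set where $\|b\|_\pm$ is bounded. Hence $b_z^{-1}E^s$ lies in the contracting subspace of $\rho(\gamma_0)$, and $b_z^{-1}E^u$ lies in the expanding one. By counting dimensions, $\rho(\gamma_0)$ is hyperbolic. If $\pi_s$ denotes its stable projection, then $b\pi_sb^{-1}$ is the field in (A1).

Let $\exp H_0$ be the hyperbolic part in the Jordan decomposition of $\gamma_0$. Then $d\rho(H_0)$ is invertible, and $\pi_s$ is its spectral projection for the negative eigenvalues. Since $H_0$ is conjugate into $\alie$, the representation $\rho$ has no zero weight.

\subsection{The algebra of stable projections}
The next statement is due to Lee and Maldonado \cite{LM26}. We give a different, shorter proof.

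\begin{proposition}\label{prop:algebra}
The unital algebra $\Acal\subset\End(V)$ generated by the projections $\rho(\gamma)\pi_s\rho(\gamma)^{-1}$, $\gamma\in\Gamma$, is the linear span of $\rho(G)$.
\end{proposition}

\begin{proof}
Since $\pi_s$ is a polynomial in $\rho(\gamma_0)$, the algebra lies in the span. For the converse it suffices to show that $d\rho(\glie)\subset\Acal$.

By Borel density, $\Acal$ is generated by all $G$-conjugates of $\pi_s$. One of them is symmetric, so $\Acal$ is closed under transposition. Thus $\Acal$ is semisimple, and the trace form is nondegenerate on it. Let $\mathsf E\colon\End(V)\to\Acal$ be the orthogonal projection for the trace form. It is an $\Acal$-bimodule map and commutes with conjugation by $\rho(G)$.

Put $\sigma=\mathsf E\circ d\rho$ and $\tau=d\rho-\sigma$. For $A,B\in\glie$ and $a\in\Acal$,
\[
[d\rho(A),a]=\mathsf E[d\rho(A),a]=[\sigma(A),a],\qquad \sigma([A,B])=[d\rho(A),\sigma(B)]=[\sigma(A),\sigma(B)].
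\]
So $\sigma$ and $\tau$ are representations of $\glie$, and $\tau$ commutes with $\Acal$. We claim that $\tau=0$.

Write $V\otimes\mathbb C$ as a sum of nonzero blocks $U\otimes U'$, with $\Acal$ acting on $U$ and its commutant on $U'$. Suppose that $\tau\ne0$ on some $U'$. Both $\sigma(H_0)$ and $\tau(H_0)$ are diagonalizable with real eigenvalues. Let $m_-<0<m_+$ be the extreme eigenvalues of $\tau(H_0)$ on $U'$. Since $\tau$ is injective there, every eigenvalue of $\ad H_0$ has absolute value at most $m_+-m_-$.

Let $e$ be an eigenvalue of $\sigma(H_0)$ on $U$. The numbers $e+m_\pm$ are eigenvalues of $d\rho(H_0)$, so they are nonzero. They have the same sign, because $\pi_s\in\Acal$ acts on the factor $U$ only. Hence $e>-m_-$ or $e<-m_+$. Eigenvalues of these two kinds differ by more than $m_+-m_-$, so each kind spans a $\sigma(\glie)$-invariant subspace. On such a subspace $\sigma(H_0)$ is traceless, yet all its eigenvalues have one sign. Both subspaces are therefore zero, which contradicts $U\ne0$.
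\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
For $a\in\Acal$ put $\Phi(a)_z=b_zab_z^{-1}$. As $\kappa$ commutes with $\Acal$, equation \eqref{eq:frame} gives
\begin{equation}\label{eq:Phi}
D_z\gamma\;\Phi(a)_z\,(D_z\gamma)^{-1}=\Phi\bigl(\rho(\gamma)a\rho(\gamma)^{-1}\bigr)_{\gamma z}.
\end{equation}
By (A1) and \eqref{eq:Phi}, the field $\Phi(a)$ is bounded H\"older for each generator $a$ of $\Acal$, hence for every $a\in\Acal$. By Proposition~\ref{prop:algebra}, this includes $a=\rho(g)$ for all $g\in G$.

Let $h_z$ be the inner product that makes $b_z$ an isometry. The maps
\begin{equation}\label{eq:neutral}
\Phi(\rho(\gamma)^{-1})_{\gamma z}\,D_z\gamma=b_{\gamma z}\,\kappa(\gamma,z)\,b_z^{-1}
\end{equation}
preserve $h$, and they and their inverses are bounded H\"older. From now on $L$ denotes this cocycle for $\gamma=\gamma_0$. By Theorem~\ref{thm:holder}, $h$ is a H\"older Riemannian metric on almost every fiber.

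Call a frame $p$ at $z$ \textbf{adapted} if it is an isometry for $h_z$ and $pap^{-1}=\Phi(a)_z$ for all $a\in\Acal$. Let $P_z$ be the set of adapted frames. It contains $b_z$ for almost every $z$. By compactness it is nonempty at every point of almost every fiber, and it is a single $C$-orbit. Equation \eqref{eq:equiv} follows from \eqref{eq:Phi} and the invariance of $h$ under \eqref{eq:neutral}.

Finally, fix a basis $a_1,\dots,a_l$ of $\Acal$ and put
\[
\psi=(\Phi(a_1),\dots,\Phi(a_l),h).
\]
In a chart, $\psi$ takes values in a single $\GL(V)$-orbit, which is an embedded copy of $\GL(V)/C$. So $P$ has local sections that are as regular as $\psi$. \qed

\section{H\"older torsion-free invariant connection $\nabla$}\label{sec5}

A family $\nabla_x$ of connections on $M$ is \textbf{invariant} if $\alpha(\gamma,x)$ carries $\nabla_x$ to $\nabla_{\gamma x}$. A dot denotes the action of a linear map on tensors.

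\begin{theorem}\label{thm:conn}
There is an invariant fiberwise H\"older family $\nabla$ of torsion-free connections.
\end{theorem}

\subsection{The measurable connection}
Let $W=\Hom(\mathrm{Sym}^2V,V)$. Torsion-free connections have the form $\nabla^0+s$, with $s$ a tensor field of type $W$. Invariance means that
\begin{equation}\label{eq:conn}
s(\gamma z)=D_z\gamma\cdot s(z)+a_\gamma(z),
\end{equation}
where $a_\gamma$ is the difference between the push-forward of $\nabla^0$ and $\nabla^0$. It is bounded H\"older because $\alpha$ is bounded in $C^{2+\eta}$.

A measurable solution exists by an argument of Zimmer; see \cite{Zim90,LM26}. In a bounded trivialization, the right side of \eqref{eq:conn} defines a cocycle into $\GL(W)\ltimes W$. By Theorem~\ref{thm:FM}, it is cohomologous to a product of an affine action of $G$ and a cocycle into a commuting compact group. By complete reducibility, $G$ has a fixed point. Averaging it over the compact group gives a common fixed point, and hence a solution $s$.

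\subsection{Proof of Theorem~\ref{thm:conn}}
Let $\rho_W$ be the representation of $G$ on $W$ induced by $\rho$, and let $\Acal_W$ be the span of $\rho_W(G)$. This algebra is semisimple, with one simple factor for each irreducible representation occurring in $W$. For $Q\in\Acal_W$, let $\Phi_W(Q)$ be the field of operators that equals $Q$ in the frame $b$. It is a linear combination of the operators induced by fields $\Phi(\rho(g))$, so it is bounded H\"older. Put
\[
\Ical=\{Q\in\Acal_W:\ \Phi_W(Q)s\text{ is fiberwise H\"older}\}.
\]
This is a left ideal. By \eqref{eq:Phi} and \eqref{eq:conn}, it is invariant under conjugation by $\rho_W(\Gamma)$. Since $\rho_W(\Gamma)$ spans $\Acal_W$, the ideal is two-sided. We show that it contains every simple factor.

\emph{The nontrivial factors.} Let $Q_-$ be the spectral projection of $\rho_W(\gamma_0)$ for the eigenvalues of modulus less than one. Let $s_-$ and $a_-$ be the images of $s$ and $a_{\gamma_0}$ under $\Phi_W(Q_-)$. On the image of $\Phi_W(Q_-)$, the map $DF^n$ contracts the norm of $h$ at a uniform exponential rate $c>0$. Iterate \eqref{eq:conn} backwards. The remainder tends to zero along return times, so almost everywhere
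\[
s_-(z)=\sum_{j\ge1}DF^{j-1}\cdot a_-(F^{-j}z).
\]
Apply \eqref{eq:tempered} to $x\mapsto\max_y\log\|h(x,y)\|_\pm$. It shows that the $j$th term has supremum at most $K(x)e^{-cj/2}$ on the fiber over $x$. The H\"older norm of this term is at most $K^{j}$, with $K$ independent of $x$. By interpolation, the series converges in a H\"older norm whose exponent does not depend on $x$. Thus $Q_-\in\Ical$. On every nontrivial irreducible representation $H_0$ has a negative eigenvalue. So $Q_-$ has a nonzero component in each corresponding factor, and $\Ical$ contains these factors.

\emph{The trivial factor.} Let $Q_0$ be the projection onto the fixed space $W^G$. On the image of $\Phi_W(Q_0)$, the actions of $DF$ and $L$ agree. Hence $s_0=\Phi_W(Q_0)s$ satisfies $s_0(Fz)=L_z\cdot s_0(z)+a_0(z)$, with $a_0$ bounded H\"older. By Theorem~\ref{thm:holder}(2), $Q_0\in\Ical$.

Therefore $1\in\Ical$, and $\nabla=\nabla^0+s$ is fiberwise H\"older. \qed

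\subsection{Invariant tensor fields}

\begin{lemma}\label{lem:tensor}
A $\Gamma$-invariant measurable tensor field is fiberwise H\"older, and its coefficient in any adapted frame is fixed by $G$.
\end{lemma}

\begin{proof}
Its coefficient $w$ in the frame $b$ satisfies $w(\gamma z)=\rho(\gamma)\kappa(\gamma,z)\cdot w(z)$. An element $\delta\in\Delta$ multiplies the norm of the component of weight $\zeta$ by $e^{\zeta(H_\delta)}$. By recurrence, $w(z)$ has weight zero almost everywhere. The same then holds for $\rho(\gamma)\cdot w(z)$, for every $\gamma\in\Gamma$. These vectors span a $G$-module on which $\alie$ acts trivially, so $G$ fixes $w(z)$. In particular the field is invariant under $L$, and Theorem~\ref{thm:holder}(2) applies.
\end{proof}

\section{Lipschitz regularity of $P$ and the connection $\wn$}\label{sec6}

We now have a H\"older reduction $P$ and an invariant H\"older connection $\nabla$. In this section we make them compatible.

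\begin{theorem}\label{thm:parallel}
There is an invariant fiberwise H\"older family of connections $\wn$ such that, on almost every fiber, $\psi$ and the torsion $T$ of $\wn$ are $C^{1+\theta}$ and $\wn$-parallel. The exponent $\theta>0$ does not depend on the fiber.
\end{theorem}

For a weight $\xi$ of $\rho$, put $E^\xi_z=pV_\xi$, where $p\in P_z$. Let $\ell(c)$ denote the $h$-length of a $C^1$ curve $c$ in a fiber. If $c$ is tangent to $E^\xi$ and $\delta\in\Delta$, then by \eqref{eq:equiv} the curve $\delta^nc$ is tangent to $E^\xi$ and
\begin{equation}\label{eq:length}
\ell(\delta^nc)=e^{n\xi(H_\delta)}\ell(c).
\end{equation}

\subsection{Lipschitz regularity}

\begin{proposition}\label{prop:lip}
The field $\psi$ is Lipschitz on almost every fiber.
\end{proposition}

\begin{proof}
For a curve $c$ in a fiber, let $\mathcal T_c$ be its $\nabla$-parallel transport. Choose adapted frames $p,p'$ at its endpoints and put $Q=(p')^{-1}\mathcal T_c\,p$. Let $e(c)=\dist(Q,C)$, in the Hilbert--Schmidt norm. This number does not depend on $p$ and $p'$.

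Let $X_k$ be the set of $x$ over which $h$, $h^{-1}$ and $\nabla-\nabla^0$ have $\theta$-H\"older norm at most $k$. For a suitable $\theta$ these sets exhaust $X$. By Gr\"onwall's inequality, over $X_k$ we have
\begin{equation}\label{eq:short}
e(c)\le K_k\,\ell(c)^\theta\qquad\text{whenever }\ell(c)\le1 .
\end{equation}
Fix $x\in X_k$ such that, for every $\delta\in\Delta$, we have $\delta^nx\in X_k$ for infinitely many $n>0$. Almost every point of $X_k$ has this property.

Let $\xi$ be a primitive weight, and let $c$ be a curve over $x$ tangent to $E^\xi$. By \eqref{eq:equiv} and the invariance of $\nabla$, the matrix of $\delta^nc$ in suitable adapted frames is $\rho(\delta)^nQ\rho(\delta)^{-n}$. Write $Q_{\zeta\zeta'}\colon V_{\zeta'}\to V_\zeta$ for the blocks of $Q$, and $Q^0$ for its block-diagonal part. The elements of $C$ are block diagonal and commute with $\rho(\delta)$. Therefore
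\begin{equation}\label{eq:blocks}
e(\delta^nc)^2=\dist(Q^0,C)^2+\sum_{\zeta\ne\zeta'}e^{2n(\zeta-\zeta')(H_\delta)}\|Q_{\zeta\zeta'}\|^2 .
\end{equation}

If $\xi(H_\delta)<0$, the left side tends to zero along the return times to $X_k$, by \eqref{eq:length} and \eqref{eq:short}. Thus $Q^0\in C$. If $\zeta-\zeta'\neq0$ is not a positive multiple of $\xi$, we can choose $\delta$ with $\xi(H_\delta)<0<(\zeta-\zeta')(H_\delta)$, and so $Q_{\zeta\zeta'}=0$. The remaining off-diagonal blocks have $\zeta-\zeta'=t\xi$ with $t\ge1$, since $\xi$ is primitive.

Now choose $\delta$ with $\xi(H_\delta)>0$, and put $\ell_n=e^{-n\xi(H_\delta)}$ for each return time $n$. By \eqref{eq:blocks}, $e(c)\le\ell_n\,e(\delta^nc)$. Together with \eqref{eq:short}, this gives
\[
e(c)\le K_k\ell_n\qquad\text{whenever }\ell(c)\le\ell_n .
\]
In a chart, $\mathcal T_c=I+O(\ell(c))$. So $\psi$ changes by at most $K(x)\ell_n$ between the endpoints of such a curve. Cut an arbitrary curve in the chart tangent to $E^\xi$ into $\lceil\ell(c)/\ell_n\rceil$ such pieces, and let $n\to\infty$. We find that $\psi$ changes by at most $K(x)\ell(c)$ along it.

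By \eqref{eq:equiv}, and since $\alpha(\gamma,x)$ is $C^2$, a bound of the same kind holds on almost every fiber for curves tangent to $p\rho(\gamma)V_\xi$, for each fixed $\gamma\in\Gamma$. The spaces $\rho(\gamma)V_\xi$, with $\xi$ primitive, span $V$ by Lemma~\ref{lem:primitive} and Borel density. Choose a basis $(v_j)$ of $V$ from these spaces and a continuous local section $p$ of $P$. Lemma~\ref{lem:lip}, applied to the frame $(pv_j)$, finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:parallel}}
Let $\clie$ be the Lie algebra of $C$. Its orthogonal complement $\mathfrak m$ for the trace form satisfies $\End(V)=\clie\oplus\mathfrak m$. Both summands are invariant under conjugation by $C$ and by $\rho(G)$.

For a Lipschitz local section $p$ of $P$, the connection form $p^{-1}\nabla p$ is defined almost everywhere. Put
\[
S=p\,(p^{-1}\nabla p)_{\mathfrak m}\,p^{-1}.
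\]
Replacing $p$ by $pc$ conjugates the connection form and adds the $\clie$-valued term $c^{-1}dc$. So $S$ is a well-defined measurable tensor field. Replacing $p$ by the adapted frame $D\gamma\,p\,\rho(\gamma)^{-1}$ conjugates the connection form by $\rho(\gamma)$. So $S$ is $\Gamma$-invariant, and it is fiberwise H\"older by Lemma~\ref{lem:tensor}.

Put $\wn=\nabla-S$. This family is invariant and fiberwise H\"older, and its connection form in an adapted frame takes values in $\clie$. Thus $\wn\psi=0$ almost everywhere. The weak derivatives of the Lipschitz field $\psi$ are therefore H\"older. So $\psi$ is $C^{1+\theta}$ and parallel, and the parallel transport $\widetilde{\mathcal T}$ of $\wn$ preserves $P$.

The torsion $T$ is an invariant field, so its coefficients are $G$-fixed by Lemma~\ref{lem:tensor}. Let $\xi$ be any weight of $\rho$, and let $c$ be a curve from $z$ to $z'$ tangent to $E^\xi$. The tensor $T_{z'}-\widetilde{\mathcal T}_c\cdot T_z$ also has a $G$-fixed coefficient. Its $h$-norm is therefore unchanged when $c$ is replaced by $\delta^nc$. Take $\xi(H_\delta)<0$, and let $n\to\infty$ along returns to a set over which $h^{\pm1}$ and $\wn-\nabla^0$ have bounded H\"older norm. By \eqref{eq:length} the norm tends to zero, so it is zero.

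Thus $T$ is parallel along all curves tangent to the bundles $E^\xi$, and these bundles span $TM$. By Lemma~\ref{lem:lip}, $T$ is Lipschitz. At each point of differentiability we get $\wn T=0$. As before, $T$ is $C^{1+\theta}$ and parallel. \qed

\section{Flatness of $\wn$ and a nilpotent Lie algebra}\label{sec7}

Fix a fiber on which Theorem~\ref{thm:parallel} holds. Let $T_0\in\Hom(\wedge^2V,V)$ be the coefficient of $T$ in one adapted frame; it is fixed by $G$. Let $C_0$ be its stabilizer in $C$, with Lie algebra $\clie_0$. The adapted frames in which $T$ has coefficient $T_0$ form a parallel principal $C_0$-bundle $P^0$. It has $C^{1+\theta}$ local sections.

\begin{theorem}\label{thm:flat}
The map $-T_0$ is a nilpotent Lie bracket on $V$, and $P^0$ has parallel local sections of class $C^{1+\theta}$.
\end{theorem}

\subsection{An algebraic lemma}
For $R\in\Hom(\wedge^2V,\clie_0)$ put
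\[
\partial R(u,v,w)=\sum_{\rm cyc}R(u,v)w,\qquad J(u,v,w)=\sum_{\rm cyc}T_0(T_0(u,v),w).
\]
The next proof combines two lemmas of \cite{LM26}. We arrange it so that the second Bianchi identity is not needed.

\begin{lemma}\label{lem:bianchi}
If $\partial R=J$, then $R=0$.
\end{lemma}

\begin{proof}
First, $\partial$ is injective. Suppose that $\partial Q=0$, and let $u\in V_\zeta$ and $v\in V_{\zeta'}$. Since $\clie_0$ preserves the weight spaces, $Q(u,v)w=-Q(v,w)u-Q(w,u)v$ lies in $V_\zeta+V_{\zeta'}$. So the image of $Q(u,v)$ is a $G$-submodule of $V$ with at most two weights. The weights of a nonzero submodule span $\alie^*$ and, counted with multiplicity, sum to zero. There are thus at least $\dim\alie+1\ge3$ of them. Hence $Q=0$.

Since $J$ is invariant under $G$ and $C_0$, so is $R$. Define a skew bracket on $\mathfrak h=\clie_0\oplus V$ by
\[
[A,A']=AA'-A'A,\qquad[A,u]=Au,\qquad[u,v]=-R(u,v)-T_0(u,v).
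\]
By $C_0$-invariance, the Jacobi identity holds whenever one argument is in $\clie_0$. For three arguments in $V$, its $V$-component is the equation $\partial R=J$. So each operator $[\ad_e,\ad_f]-\ad_{[e,f]}$ kills $\clie_0$ and maps $V$ into $\clie_0$. Consequently
\begin{equation}\label{eq:trace}
\tr\bigl(B\,[\ad_e,\ad_f]\bigr)=\tr\bigl(B\ad_{[e,f]}\bigr)
\end{equation}
for every operator $B$ that preserves both $\clie_0$ and $V$.

Choose $H\in\alie$ on which no weight of $\rho$ vanishes. Let $D$ act as $d\rho(H)$ on $V$ and as $0$ on $\clie_0$. By $G$-invariance, $\ad_{De}=[D,\ad_e]$. Put $\mathsf k(e,f)=\tr(\ad_e\ad_f)$. For $u\in V$ and $A\in\clie_0$,
\[
\tr(D\ad_{Du})=\tr(D[D,\ad_u])=0,\qquad \tr(D\ad_A)=\tr(d\rho(H)A)=0,
\]
the latter because $d\rho(H)$ is symmetric and $A$ is skew. As $DV=V$, we get $\tr(D\ad_e)=0$ for all $e\in\mathfrak h$. By \eqref{eq:trace}, $\mathsf k(Du,f)=\tr(D[\ad_u,\ad_f])=0$. Thus $\mathsf k(V,\mathfrak h)=0$.

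Using this, and \eqref{eq:trace} with $B=\ad_A$, we obtain
\[
-\mathsf k(R(u,v),A)=\mathsf k([u,v],A)=\tr(\ad_u[\ad_v,\ad_A])=\mathsf k(u,[v,A])=0 .
\]
The compact group $C_0$ acts faithfully on $\mathfrak h$, so $\mathsf k$ is negative definite on $\clie_0$. Hence $R=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}
Let $p$ be a $C^{1+\theta}$ section of $P^0$ over a coordinate ball. The coframe $\vartheta=p^{-1}$ is $C^1$. The form $\omega=p^{-1}\wn p$ is continuous, with values in $\clie_0$. They satisfy
\[
d\vartheta+\omega\wedge\vartheta=\Theta,\qquad \Theta(Z,Z')=T_0(\vartheta Z,\vartheta Z').
\]
The curvature $\Omega=d\omega+\omega\wedge\omega$ is a $\clie_0$-valued distribution of order at most one, so it can be multiplied by $C^1$ functions. In particular, $R(u,v)=\Omega(pu,pv)$ defines a distribution with values in $\Hom(\wedge^2V,\clie_0)$.

Differentiating the structure equation gives $\Omega\wedge\vartheta=d\Theta+\omega\wedge\Theta$. On the right the terms containing $\omega$ cancel, because $\clie_0$ annihilates $T_0$. What remains is $\partial R=J$. Pair this equation with a test function of integral one, and apply Lemma~\ref{lem:bianchi}. Such test functions span all test functions, so $\Omega=0$ and $J=0$.

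The equation $J=0$ is the Jacobi identity for $-T_0$. This Lie algebra has the invertible derivation $d\rho(H_0)$, so it is nilpotent by Jacobson's theorem \cite{Jac55}.

Let $\omega_\epsilon$ be a mollification of $\omega$. Since $\Omega=0$, its curvature is $\omega_\epsilon\wedge\omega_\epsilon-(\omega\wedge\omega)_\epsilon$, which tends to zero locally uniformly. The holonomy of $\omega_\epsilon$ around a piecewise smooth loop in a smaller ball therefore tends to the identity. It also tends to the holonomy of $\omega$. So parallel transport is locally independent of the path, and it defines parallel sections of $P^0$. They are $C^{1+\theta}$ because the coefficients of $\wn$ are $\theta$-H\"older. \qed

\section{Nilpotent group, deck group, and the transfer map}\label{sec8}

An infranilmanifold $Y=\Pi\backslash N$ has a canonical connection $\nabla^Y$, for which the left-invariant fields on $N$ are parallel. A $C^2$ diffeomorphism of $Y$ preserves $\nabla^Y$ exactly when it is affine. We use the following generalized Bieberbach theorems.

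\begin{theorem}[Auslander \cite{Aus60}; Lee--Raymond \cite{LR85}]\label{thm:bieb}
Let $N$ be a simply connected nilpotent Lie group, and let $C_0<\Aut(N)$ be compact. If $\Pi<N\rtimes C_0$ acts freely, properly discontinuously and cocompactly on $N$, then $\Pi\backslash N$ is an infranilmanifold. Two infranilmanifolds with isomorphic fundamental groups are affinely diffeomorphic.
\end{theorem}

\begin{proposition}\label{prop:develop}
There is an infranilmanifold $Y$ such that, for almost every $x$, some $C^{2+\theta}$ diffeomorphism $M\to Y$ carries $\wn_x$ to $\nabla^Y$.
\end{proposition}

\begin{proof}
Fix a fiber as in \S\ref{sec7}. Let $N$ be the simply connected group with Lie algebra $(V,-T_0)$, and let $\vartheta_N$ be its left Maurer--Cartan form. By Theorem~\ref{thm:flat}, the lift of $P^0$ to the universal cover $\widetilde M$ has a global parallel section $p$. Its $C^{1+\theta}$ vector fields satisfy $[pu,pv]=-pT_0(u,v)$.

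By the Frobenius theorem and simple connectivity, there is a $C^1$ map $f\colon\widetilde M\to N$ with $f^*\vartheta_N=p^{-1}$. This equation expresses $df$ through $f$ and $p$, so $f$ is $C^{2+\theta}$. The map $f$ is a local isometry from the complete lifted metric $h$ to a left-invariant metric on $N$. It is therefore a covering, and hence a diffeomorphism.

A deck transformation preserves the lifts of $\wn$ and $P^0$, so it sends $p$ to $pc$ for a constant $c\in C_0$. As $C_0$ preserves $T_0$, we may regard it as a compact subgroup of $\Aut(N)$. Thus $f$ conjugates the deck group into $N\rtimes C_0$. By Theorem~\ref{thm:bieb}, $f$ descends to a diffeomorphism of $M$ onto an infranilmanifold, and it carries $\wn_x$ to the canonical connection. This infranilmanifold has fundamental group $\pi_1(M)$. Up to affine diffeomorphism, it is therefore independent of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
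After discarding a null set, $x\mapsto\wn_x$ is a Borel map into the separable space of continuous connections on $M$. So the pairs $(x,\varphi)$ with $\varphi_*\wn_x=\nabla^Y$ form a Borel subset of $X\times\Diff^2(M,Y)$. By Proposition~\ref{prop:develop}, its projection to $X$ is conull. The von Neumann selection theorem gives a measurable choice $x\mapsto\varphi(x)$. Each $\varphi(x)$ differs from the map in Proposition~\ref{prop:develop} by an element of $\Aff(Y)$, so it is $C^{2+\theta}$.

Since $\wn$ is invariant, $\varphi(\gamma x)\circ\alpha(\gamma,x)\circ\varphi(x)^{-1}$ preserves $\nabla^Y$. Hence it is affine.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibered}]
The conditional measures of the volume on the fibers are smooth, and $\Gamma$ permutes them. By Moser's theorem with parameters, $B$ is covered by finitely many closed discs, over each of which a smooth trivialization carries these measures to a fixed volume on the model fiber $M$. Choose a Borel partition of $B$ subordinate to this cover. In the resulting trivialization the action is given by a volume-preserving Anosov cocycle over $B$, bounded in $C^3$. Apply Theorem~\ref{thm:main}.
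\end{proof}

\end{document}
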